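# Super-expanders and girth: a sharp existence theorem, and expanders in uniformly convex spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafforgue and Mendel–Naor constructed super-expanders. Mendel and Naor asked whether every expander sequence is a super-expander, and whether super-expanders can have logarithmic girth. We answer both questions negatively. There is one uniformly convex Banach space into which every sequence of finite connected graphs with girth tending to infinity embeds coarsely, and random regular graphs embed into it as well. We also strengthen the Mendel–Naor existence theorem to cubic graphs of any prescribed girth $g$, with Poincaré constants $O_X(g^{2-\delta_X})$, and prove that this dependence on $g$ is optimal.

## 1. Introduction

Graphs are finite, connected and, unless stated otherwise, simple. The shortest-path metric is denoted by $d$. Banach spaces are real. For a regular graph $G=(V,E)$ and a Banach space $X$, let $\gamma(G,X)$ be the least $\gamma$ such that every $f:V\to X$ satisfies
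$$\frac1{|V|^2}\sum_{x,y\in V}\|f(x)-f(y)\|^2\le \frac{\gamma}{|E|}\sum_{\{x,y\}\in E}\|f(x)-f(y)\|^2 .$$
A *super-expander* is a sequence $(G_n)$ of regular graphs of fixed degree, with $|V(G_n)|\to\infty$, such that $\sup_n\gamma(G_n,X)<\infty$ for every superreflexive $X$. Such a sequence does not embed coarsely into any uniformly convex space.

### Previous results

The main theorem of Mendel and Naor [MN, Theorem 1.1] states that cubic super-expanders exist. The first super-expanders are due to Lafforgue [La], whose graphs are expanders with respect to all spaces of nontrivial type. Later examples include the finite quotients of $SL_n(\mathbb Z)$ for $n\ge3$ (Oppenheim [Op]) and of general higher rank lattices (de Laat and de la Salle [LS]).

Two strengthenings are proposed as open problems in [MN, §1.1].

1. Is every expander sequence a super-expander?
2. Is there a sequence of graphs of bounded degree and logarithmic girth that embeds coarsely into no superreflexive space?

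See [GJV, §9.4.1] and [Al, §1.1] for later statements of these problems. Towards the first, every expander sequence has bounded $\gamma(\cdot,X)$ in each of the following cases:

- $X=L_p$ with $p<\infty$ [Ma];
- the unit ball of $X$ embeds uniformly into Hilbert space [Oz];
- $X$ is uniformly curved [Pi2].

Quantitative bounds for Banach lattices of finite cotype are in [ADTT, Po]. In the other direction, expanders of large girth embed into CAT(0) spaces [Ko]. Cheng and Liu [CL] recently found a space of finite cotype that coarsely contains every separable metric space. By Lafforgue's theorem, that space has trivial type. To our knowledge, no expander sequence was known to embed coarsely into any space of nontrivial type.

### New results

Our first theorem is the optimal form of the existence theorem with respect to girth.

**Theorem 1.**

(a) There are cubic graphs $G_{g,n}$ ($g\ge3$, $n\ge1$) of girth at least $g$, with $|V(G_{g,n})|\to\infty$ as $n\to\infty$, that have the following property. For every superreflexive $X$ there are $C_X,\delta_X>0$ such that
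$$\gamma(G_{g,n},X)\le C_X\,g^{2-\delta_X}\qquad\text{for all }g,n.$$

(b) For every $\delta\in(0,2)$ there are a uniformly convex space $X$ and $c>0$ such that every regular graph $G$ of degree at least $3$ and girth at least $g\ge 3$ satisfies
$$\gamma(G,X)\ge c\,g^{2-\delta}.$$

Part (a) uses the Mendel–Naor graphs as an input and is the easier half. Part (b) follows from the next theorem, which is our main result. A graph is *$r$-tangle-free* if every ball of radius $r$ induces a subgraph with at most one cycle. This holds in particular when the girth exceeds $2r+1$.

**Theorem 2.** For every $\alpha\in(0,1)$ there are a separable uniformly convex Banach space $X_\alpha$ and $c_\alpha>0$ with the following property. For every integer $r\ge0$, every $r$-tangle-free graph $G=(V,E)$ admits a map $f:V\to X_\alpha$ with
$$c_\alpha\min\{d(x,y),r\}^\alpha\le\|f(x)-f(y)\|\le d(x,y)\qquad(x,y\in V).$$

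No bound on the degrees is assumed. By Theorem 1(a), one cannot take $\alpha=1$, and no single uniformly convex space works for all $\alpha<1$.

**Corollary 3.**

(i) Every sequence of graphs with girth tending to infinity embeds coarsely into $X_\alpha$, with the same moduli.

(ii) Fix the degree, at least $3$. The Ramanujan graphs of [LPS], and with probability tending to $1$ a uniformly random regular graph, admit maps into $X_\alpha$ with
$$c\,d(x,y)^\alpha\le\|f(x)-f(y)\|\le d(x,y).$$
Here $c>0$ depends only on $\alpha$ and the degree.

(iii) For every super-expander $(G_n)$ there are $c,\Lambda>0$ such that, for all large $n$, the graph $G_n$ contains at least $c|V(G_n)|$ vertex-disjoint cycles of length at most $\Lambda$.

Thus both problems have negative answers. Since $X_\alpha$ coarsely contains expanders, it is a uniformly convex space that is not uniformly curved [Pi2], whose unit ball does not embed uniformly into Hilbert space [Oz], and which fails Property (H) of Kasparov and Yu [B+].

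### Method and standard facts

Superreflexivity can be certified by looking at only $k$ vectors at a time, for one fixed large $k$. We put a Euclidean norm on the vectors supported on each set of at most $k^j$ vertices. These norms increase by at most a constant factor, independent of $k$, when the set is enlarged and $j$ is replaced by $j+1$. They can therefore be glued into a superreflexive norm (§2).

The Euclidean norms (§4) are built from the vectors that Pytlik and Szwarc [PS] used to construct uniformly bounded representations of free groups. They control a slowly varying, finitely supported function of the distance (§3), which gives the embedding (§5). The gluing is inspired by the interpolation spaces of Pisier and Xu [PX].

We use the following classical facts.

- **(F1)** (James [Ja]) If $X$ is not superreflexive, then for every $n$ there are $x_1,\dots,x_n\in X$ and $\varphi_1,\dots,\varphi_n\in X^*$, all of norm at most $1$, with $\varphi_i(x_j)=\frac12$ for $i\le j$ and $\varphi_i(x_j)=0$ for $i>j$.
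- **(F2)** (Enflo [En], Day [Da]) A Banach space is superreflexive if and only if it has an equivalent uniformly convex norm. An $\ell_2$-sum of spaces with a common modulus of uniform convexity is uniformly convex.
- **(F3)** (Beauzamy [Be]) Let $\mathcal E\subset\mathcal F$ be a continuous inclusion of Banach spaces, with $\mathcal E$ separable and superreflexive, and let $0<\theta<1$. The real interpolation space $Y=(\mathcal F,\mathcal E)_{\theta,2}$ is separable and superreflexive. As for any real interpolation space,
$$\|v\|_{\mathcal F}\lesssim\|v\|_Y\lesssim\|v\|_{\mathcal F}^{1-\theta}\|v\|_{\mathcal E}^{\theta}\qquad(v\in\mathcal E).$$
- **(F4)** (Pisier [Pi1]) If $X$ is superreflexive, there are $p\in(1,2]$ and $C$ such that all $X$-valued martingale difference sequences satisfy $\|\sum_t D_t\|_{L_2(X)}\le C(\sum_t\|D_t\|_{L_2(X)}^p)^{1/p}$.

## 2. Gluing Euclidean norms

Let $q\ge0$ be a function on a real vector space $U$ with $q(\lambda x)=|\lambda|q(x)$, and let $A\ge1$. We say that $q$ has **property $H(k,A)$** if for all $x_1,\dots,x_k\in U$ there are a Hilbert space $H$, a linear map $T:H\to U$ and vectors $h_1,\dots,h_k\in H$ such that
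$$q(Th)\le|h|\quad(h\in H),\qquad Th_i=x_i,\qquad |h_i|\le A\,q(x_i).$$
If a family of norms has $H(k,A)$, then so does their $\ell_2$-sum: take the direct sum of the maps $T$.

**Lemma 4.** If the norm of a Banach space has $H(2^n,A)$ for an integer $n>16A^2$, then the space is superreflexive.

*Proof.* Otherwise take $x_j,\varphi_j$ ($1\le j\le 2^n$) from (F1), and let $T$ and $h_j$ be as above. For a dyadic interval $I\subset\{1,\dots,2^n\}$, let $h_I$ be the mean of the $h_j$ with $j\in I$. If $I',I''$ are the left and right halves of $I$ and $i=\min I''$, then
$$|h_{I''}-h_{I'}|\ge\varphi_i\big(T(h_{I''}-h_{I'})\big)=\tfrac12 .$$
The parallelogram law gives $\frac12(|h_{I'}|^2+|h_{I''}|^2)\ge|h_I|^2+\frac1{16}$. Iterating over the $n$ levels gives $A^2\ge n/16$, a contradiction. ∎

The next lemma is a finite form of Kalton's theorem that nontrivial type implies local convexity [Ka]. The proof uses Maurey's sampling argument.

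**Lemma 5.** Let $U$ be finite-dimensional. Suppose that $q$ has $H(k,A)$ with $k\ge16A^4$, and that $q\ge p$ for some norm $p$. Then there is a norm with $p\le\|\cdot\|\le q\le2A^2\|\cdot\|$. In particular, this norm has $H(k,2A^3)$.

*Proof.* Let $\mathcal B=\{q\le1\}$ and let $\|\cdot\|$ be the gauge of $\operatorname{conv}\mathcal B$. Then $p\le\|\cdot\|\le q$. With independent random signs $\epsilon_i$, property $H(k,A)$ gives
$$q\Big(\sum_{i\le k}x_i\Big)\le A\sum_{i\le k}q(x_i),\qquad \mathbb E\,q\Big(\sum_{i\le k}\epsilon_ix_i\Big)\le A\Big(\sum_{i\le k}q(x_i)^2\Big)^{1/2}.$$
Iterating the first inequality on a basis expansion shows that $q$ is bounded on bounded sets. Hence $M=\sup_{\operatorname{conv}\mathcal B}q$ is finite, and $q\le M\|\cdot\|$.

Let $x\in\operatorname{conv}\mathcal B$. Take independent, identically distributed, finitely supported random vectors $Y_1,\dots,Y_k\in\mathcal B$ with mean $x$. By symmetrization,
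$$\mathbb E\Big\|x-\frac1k\sum_iY_i\Big\|\le\frac2k\,\mathbb E\Big\|\sum_i\epsilon_iY_i\Big\|\le\frac{2A}{\sqrt k}\le\frac1{2A}.$$
So some value $y$ of $\frac1k\sum_i Y_i$ satisfies $q(x-y)\le M/(2A)$. Also $q(y)\le A$. Therefore $q(x)\le A^2+M/2$. Taking the supremum over $x$ gives $M\le2A^2$. ∎

For $S\subset W$, we identify $\mathbb R^S$ with the vectors in $\mathbb R^W$ supported on $S$.

**Proposition 6.** Let $C\ge1$, let $k\ge256C^4$ be an integer, and let $p$ be a norm on $\mathbb R^W$, where $W$ is a finite nonempty set. Suppose that for each $j\ge1$ and each $S\subset W$ with $1\le|S|\le k^j$ we have a Euclidean norm $|\cdot|_{j,S}$ on $\mathbb R^S$. Suppose also that for all $v\in\mathbb R^S$:

- **(G1)** $|v|_{j+1,S'}\le C|v|_{j,S}$ whenever $S\subset S'\subset W$ and $|S'|\le k^{j+1}$;
- **(G2)** $p(v)\le2^{-j}|v|_{j,S}$.

Then there is a norm on $\mathbb R^W$ with property $H(k,16C^3)$ such that $p\le\|\cdot\|$ and $\|\delta_x\|\le|\delta_x|_{1,\{x\}}$ for all $x\in W$.

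*Proof.* Define
$$q(v)=\inf\Big\{\Big(\sum_j|v_j|_{j,S_j}^2\Big)^{1/2}:\ v=\sum_{j\ge1}v_j,\ \ v_j\in\mathbb R^{S_j},\ \ 1\le|S_j|\le k^j\Big\},$$
where the sums are finite. This is finite because $k^j\ge|W|$ for large $j$. By (G2) and Cauchy–Schwarz, $q\ge p$. Clearly $q(\delta_x)\le|\delta_x|_{1,\{x\}}$.

Given $x_1,\dots,x_k\in\mathbb R^W$, choose decompositions $x_i=\sum_{j\le J}v_{i,j}$, with sets $S_{i,j}$, of cost at most $2q(x_i)$. The set $S'_j=\bigcup_iS_{i,j}$ has at most $k^{j+1}$ elements. Let $H$ be the Hilbert sum of the spaces $(\mathbb R^{S_j'},|\cdot|_{j+1,S'_j})$ for $j\le J$, and let $T$ add the components. Then $q(Th)\le|h|$ by the definition of $q$. By (G1), the vector $h_i=(v_{i,j})_j$ has norm at most $2Cq(x_i)$. So $q$ has $H(k,2C)$, and Lemma 5 applies. ∎

## 3. A slowly varying kernel

**Lemma 7.** For every even integer $\beta\ge2$ there are $\kappa\in(0,1]$ and $B\ge1$ with the following property. For each integer $m\ge1$, define
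$$K(n)=\exp(-6n^\beta/m^{\beta-1})\quad(0\le n<m),\qquad K(n)=0\quad(n\ge m),$$
and let $Q(w)=\sum_nK(n)w^n$. Then
$$|K(n+1)-K(n)|\le Bm^{-1+1/\beta}\qquad(n\ge0),\tag{1}$$
$$|Q(e^{s+\kappa|b|-\mathrm ib})|\le Bm\,e^{Bms}\qquad(s\ge0,\ |b|\le\pi).\tag{2}$$

*Proof.* Constants in this proof depend only on $\beta$. Put
$$\beta'=\frac{\beta}{\beta-1}\in(1,2],\qquad R=\Big(\frac{m^{\beta-1}}6\Big)^{1/\beta},\qquad \phi(x)=e^{-(x/R)^\beta}.$$
Then $6^{-1/2}\le R\le m$ and $R^{\beta'}\le m$. Also $\phi(n)\le e^{-6n}$ for $n\ge m$. Inequality (1) follows from $|\phi'|\le\beta/R$ and $\phi(m)\le e^{-6m}$.

Let $\Phi(\xi)=\int_{\mathbb R}e^{-x^\beta+x\xi}\,dx$. We recall the standard estimate
$$|\Phi(\xi_1+\mathrm i\xi_2)|\le C_1\exp\big(C_1|\xi_1|^{\beta'}-c_1|\xi_2|^{\beta'}\big).\tag{3}$$
To prove it, shift the line of integration to $\mathbb R+\mathrm iy$. Young's inequality gives $\operatorname{Re}(x+\mathrm iy)^\beta\ge x^\beta/2-C_2y^\beta$ and $x\xi_1\le x^\beta/4+C_1|\xi_1|^{\beta'}$. So the integrand has modulus at most
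$$\exp\big(-x^\beta/4+C_1|\xi_1|^{\beta'}+C_2y^\beta-y\xi_2\big).$$
Minimizing over $y$ and integrating gives (3). Now fix $\kappa\in(0,1]$ with $2C_1\kappa^{\beta'}\le c_1/2$.

Write $a=s+\kappa|b|$ and $\zeta=a-\mathrm ib$. If $s\ge1$, then $a\le5s$, so $|Q(e^\zeta)|\le me^{5ms}$.

If $s\le1$, then $0\le a\le5$, and
$$\Big|Q(e^\zeta)-\sum_{n\in\mathbb Z}\phi(n)e^{n\zeta}\Big|\le\sum_{n<0}\phi(n)+\sum_{n\ge m}e^{-n}\lesssim m .$$
By Poisson summation, the sum over $\mathbb Z$ equals $R\sum_{l\in\mathbb Z}\Phi(R(a+\mathrm ib_l))$, where $b_l=2\pi l-b$. We have $|b_l|\ge\max\{|b|,\pi|l|\}$, and therefore $a^{\beta'}\le2s+2\kappa^{\beta'}|b_l|^{\beta'}$. By (3), this sum has modulus at most
$$C_1R\,e^{2C_1ms}\sum_{l\in\mathbb Z}\exp\big(-\tfrac{c_1}2(\pi R|l|)^{\beta'}\big)\lesssim m\,e^{2C_1ms}.$$
This proves (2). ∎

For $s>0$ put
$$z_s(b)=e^{-s-\kappa|b|+\mathrm ib}\qquad(|b|\le\pi).$$
This closed curve winds once around $0$, and $|dz/z|\le\sqrt2\,db$ on it. Cauchy's formula gives $K(n)=\frac1{2\pi\mathrm i}\oint z^nQ(1/z)\frac{dz}z$. So by (2), every finitely supported sequence $(c_n)_{n\ge0}$ satisfies
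$$\Big|\sum_nK(n)c_n\Big|\le\sqrt2\,Bm\,e^{Bms}\Big(\frac1{2\pi}\int_{-\pi}^\pi\Big|\sum_nc_nz_s(b)^n\Big|^2db\Big)^{1/2}.\tag{4}$$

## 4. Compatible Euclidean norms on a locally tree-like graph

Fix $\kappa$ as above and put $C_0=13/\kappa$. Let $G=(V,E)$ be a graph and $\ell\ge1$ an integer. Let $W=W_\ell(G)$ be the set of vertices $o$ such that the ball of radius $\ell$ around $o$ induces a tree.

For each pair $x,o\in V$, fix a shortest path $[x,o]$. For complex $z$ with $|z|<1$, define a linear map $M_o^z:\mathbb R^V\to\mathbb C^V$ by
$$M_o^z\delta_x=\frac{z^{d(x,o)}}{\sqrt{1-|z|^2}}\,\delta_o+\sum_{u\in[x,o]\setminus\{o\}}z^{d(x,u)}\delta_u .$$
For a weight $w:V\to(0,\infty)$, write $\|F\|_w^2=\sum_uw(u)|F(u)|^2$. Call $w$ *$s$-slow* if $w(u)\le e^sw(u')$ for all adjacent $u,u'$.

**Lemma 8 (change of root).** Let $s>0$ and $z=z_s(b)$, and let $w$ be $s$-slow. Let $o\in W$ and $y\in V$. If $v$ is supported on $\{x:d(x,o)+d(x,y)\le\ell\}$, then
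$$\|M_y^zv\|_w\le C_0\|M_o^zv\|_w .$$

*Proof.* Assume $v\ne0$. For $x$ in the support of $v$, both $[x,o]$ and $[x,y]$ lie in the ball of radius $\ell$ around $o$. They are therefore paths in that tree. Let $o=u_0,u_1,\dots,u_N=y$ be the tree path from $o$ to $y$, and let $u_{n(x)}$ be the projection of $x$ onto it. Off this path, $M_o^zv$ and $M_y^zv$ agree.

Put $c_n=\sum_{x:\,n(x)=n}v(x)z^{d(x,u_n)}$ for $0\le n\le N$, and $c_n=0$ for all other $n\in\mathbb Z$. Define
$$U_n=\sum_{l\ge0}z^lc_{n+l},\qquad U'_n=\sum_{l\ge0}z^lc_{n-l}\qquad(n\in\mathbb Z).$$
Let $w_n=w(u_n)$ for $0\le n\le N$. Extend this by $w_n=w_0$ for $n<0$ and $w_n=w_N$ for $n>N$.

We have $U_n=0$ for $n>N$, and $U_n=z^{-n}U_0$ for $n\le0$. Summing the geometric series, and arguing symmetrically for $U'$, we obtain
$$\sum_{n\in\mathbb Z}w_n|U_n|^2=\sum_{n=0}^Nw_n|M_o^zv(u_n)|^2,\qquad \sum_{n\in\mathbb Z}w_n|U'_n|^2=\sum_{n=0}^Nw_n|M_y^zv(u_n)|^2 .$$
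Since $c_n=U_n-zU_{n+1}$,
$$U'_n=-zU_{n+1}+(1-z^2)\sum_{l\ge0}z^lU_{n-l}.$$
Translation by $l$ has norm at most $e^{s|l|/2}$ on $\ell_2(\mathbb Z,(w_n))$. With $a=s+\kappa|b|$, we have $|z|e^{s/2}\le e^{-a/2}$. Hence, in that space,
$$\|U'\|\le\Big(1+\frac{|1-z^2|}{1-e^{-a/2}}\Big)\|U\|.$$
Finally,
$$|1-z^2|\le\min\{2,\,2(a+|b|)\}\le\frac4\kappa\min\{a,1\},\qquad 1-e^{-a/2}\ge\frac13\min\{a,1\}.$$
So the factor is at most $1+12/\kappa\le C_0$. ∎

We now average over roots with a slowly varying partition of unity. Let $t\ge2$ be an integer and put
$$s=s(t)=\frac{12\log t}{\ell}.$$
Note that $(1-e^{-s})^{-1}\le1+1/s\le2\ell$. For $S\subset W$ with $1\le|S|\le t$, and for $o\in S$, define
$$\pi_o^S(u)=\frac{e^{-s\,d(u,o)/4}}{\sum_{o'\in S}e^{-s\,d(u,o')/4}}\qquad(u\in V).$$
These weights are $(s/2)$-slow, and $\sum_{o\in S}\pi_o^S=1$. For $x\in S$ we have $\pi_o^S(x)\le e^{-s\,d(x,o)/4}$. Define a Euclidean norm on $\mathbb R^S$ by
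$$N_{t,S}(v)^2=\ell\|v\|_2^2+\frac1{2\pi}\int_{-\pi}^\pi\sum_{o\in S}\big\|M_o^{z_s(b)}v\big\|_{\pi_o^S}^2\,db .$$

**Lemma 9.** Let $\emptyset\ne S\subset S'\subset W$ with $|S'|\le t$, and let $v\in\mathbb R^S$. Then:

(a) $N_{t,\{x\}}(\delta_x)^2\le3\ell$ for every $x\in W$;

(b) $N_{t,S'}(v)\le6C_0N_{t,S}(v)$;

(c) for every $y\in V$,
$$\Big(\frac1{2\pi}\int_{-\pi}^\pi\Big|\sum_xv(x)z_s(b)^{d(x,y)}\Big|^2db\Big)^{1/2}\le6C_0N_{t,S}(v).$$

*Proof.* Fix $z=z_s(b)$ and omit it from the notation. Part (a) follows from $(1-|z|^2)^{-1}\le2\ell$.

Let $y\in V$. Let $\rho$ be an $(s/2)$-slow weight with $\rho(x)\le e^{-s\,d(x,y)/4}$ for all $x\in S$. We claim that
$$\|M_yv\|_\rho^2\le2C_0^2\sum_{o\in S}\|M_ov\|_{\rho\pi_o^S}^2+\frac{32C_0^2\,\ell}{t}\|v\|_2^2 .\tag{5}$$

Fix $o\in S$ and let $w=\rho\pi_o^S$, which is $s$-slow. Write $v=v'+v''$, where $v'$ is the restriction of $v$ to $\{x:d(x,o)+d(x,y)\le\ell\}$. If $x$ is in the support of $v''$, then $w(x)\le e^{-s\ell/4}=t^{-3}$. It follows that $w(u)\le t^{-3}e^{s\,d(x,u)}$ for all $u$. Since $|z|\le e^{-s}$, for $o'\in\{o,y\}$ we get
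$$\|M_{o'}\delta_x\|_w^2\le t^{-3}\Big(\frac1{1-|z|^2}+\sum_{n\ge0}e^{-sn}\Big)\le4\ell t^{-3}.$$
As $\|v\|_1\le\sqrt t\,\|v\|_2$, both $\|M_ov''\|_w$ and $\|M_yv''\|_w$ are at most $\eta=2\sqrt\ell\,\|v\|_2/t$. Lemma 8, applied to $v'$, now gives
$$\|M_yv\|_w\le C_0(\|M_ov\|_w+\eta)+\eta\le C_0\|M_ov\|_w+2C_0\eta .$$
Squaring and summing over the at most $t$ points $o\in S$ proves (5).

For (b), apply (5) with $\rho=\pi_y^{S'}$ and sum over $y\in S'$. This gives
$$\sum_{y\in S'}\|M_yv\|^2_{\pi_y^{S'}}\le2C_0^2\sum_{o\in S}\|M_ov\|^2_{\pi_o^S}+32C_0^2\,\ell\|v\|_2^2 .$$
Integrating over $b$ yields (b).

For (c), apply (5) with $\rho(u)=e^{-s\,d(u,y)/4}\le1$. Then use
$$\Big|\sum_xv(x)z^{d(x,y)}\Big|\le|M_yv(y)|\le\|M_yv\|_\rho$$
and integrate over $b$. ∎

## 5. The embedding

### One scale

**Proposition 10.** For every $\varepsilon\in(0,1)$ there are a separable uniformly convex space $Y$, an integer $L\ge1$ and a constant $C_\varepsilon$ with the following property. For every graph $G$ and every integer $m\ge1$ there is a map $f_m:W_{Lm}(G)\to Y$ such that, for all $x,y\in W_{Lm}(G)$,
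$$\|f_m(x)\|\le C_\varepsilon m^\varepsilon,\qquad\|f_m(x)-f_m(y)\|\le C_\varepsilon m^{\varepsilon-1}d(x,y),$$
$$d(x,y)\ge m\ \Longrightarrow\ \|f_m(x)-f_m(y)\|\ge1 .$$

*Proof.* Choose constants in the following order. All of them depend only on $\varepsilon$.

1. Fix an even integer $\beta\ge2/\varepsilon$, and let $\theta=\varepsilon/5$.
2. Take $\kappa$ and $B$ from Lemma 7. Put $C_0=13/\kappa$ and $C=48C_0$.
3. Let $k=2^{n_0}$ for an integer $n_0>16(16C^3)^2$. In particular $k\ge256C^4$.
4. Let $L=\lceil18B\log k\rceil$.

Given $G$ and $m$, put $\ell=Lm$ and $W=W_\ell(G)$. We may assume $W\ne\emptyset$. With $K$ as in Lemma 7, define a norm on $\mathbb R^W$ by
$$\|v\|_{\mathcal F}=\max\Big\{\frac{\|v\|_2}m,\ \max_{y\in V}\Big|\sum_xK(d(x,y))v(x)\Big|\Big\}.$$
Recall that $0\le K\le1$, that $K(0)=1$, and that $K(n)=0$ for $n\ge m$. Together with (1), this gives
$$\|\delta_x\|_{\mathcal F}\le1,\qquad\|\delta_x-\delta_y\|_{\mathcal F}\le2Bm^{-1+1/\beta}d(x,y),\qquad\|\delta_x-\delta_y\|_{\mathcal F}\ge1\ \text{ if }d(x,y)\ge m.\tag{6}$$

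For $j\ge1$, $S\subset W$ with $1\le|S|\le k^j$, and $v\in\mathbb R^S$, set
$$|v|_{j,S}^2=64^j\sum_{n\ge j}4^{-n}N_{k^n,S}(v)^2 .$$
By Lemma 9(a) and (b), $N_{k^n,S}(v)$ is bounded in $n$. So the series converges and defines a Euclidean norm. Lemma 9(a) gives $|\delta_x|_{1,\{x\}}\le8\sqrt\ell$. Applying Lemma 9(b) to each term with $n\ge j+1$ gives (G1), with constant $8\cdot6C_0=C$.

Next we check (G2). For $s=s(k^j)$ we have
$$Bms=\frac{12Bj\log k}{L}\le j\log2 .$$
Apply (4) with $c_n=\sum_{x:\,d(x,y)=n}v(x)$, and then Lemma 9(c). Since also $\|v\|_2\le N_{k^j,S}(v)\le4^{-j}|v|_{j,S}$, we obtain
$$\|v\|_{\mathcal F}\le9BC_0m\,2^jN_{k^j,S}(v)\le9BC_0m\,2^{-j}|v|_{j,S}.$$
So (G2) holds for $p=\|\cdot\|_{\mathcal F}/(9BC_0m)$.

Multiply the norm given by Proposition 6 by $9BC_0m$. The result is a norm $\|\cdot\|_{\mathcal E}$ on $\mathbb R^W$ with property $H(k,16C^3)$ such that
$$\|\cdot\|_{\mathcal F}\le\|\cdot\|_{\mathcal E},\qquad\|\delta_x\|_{\mathcal E}\le72BC_0\sqrt L\,m^{3/2}.\tag{7}$$

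There are countably many pairs $(G,m)$ up to isomorphism. Let $\mathcal E$ and $\mathcal F$ be the $\ell_2$-sums, over all these pairs, of the spaces $(\mathbb R^W,\|\cdot\|_{\mathcal E})$ and $(\mathbb R^W,\|\cdot\|_{\mathcal F})$ respectively. Then $\mathcal E\subset\mathcal F$ contractively. The space $\mathcal E$ is separable and has $H(k,16C^3)$, so it is superreflexive by Lemma 4.

Let $Y=(\mathcal F,\mathcal E)_{\theta,2}$. By (F2) and (F3), we may give $Y$ an equivalent uniformly convex norm satisfying
$$\|v\|_{\mathcal F}\le\|v\|_Y\lesssim_\varepsilon\|v\|_{\mathcal F}^{1-\theta}\|v\|_{\mathcal E}^\theta\qquad(v\in\mathcal E).$$
Let $f_m(x)$ be the vector $\delta_x$ in the summand indexed by $(G,m)$. The three assertions follow from (6) and (7), because $3\theta/2\le\varepsilon$ and
$$\Big(-1+\frac1\beta\Big)(1-\theta)+\frac{3\theta}2\le-1+\frac1\beta+\frac{5\theta}2\le\varepsilon-1 .$$
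∎

### Proof of Theorem 2

Apply Proposition 10 with $\varepsilon=(1-\alpha)/2$. Let $p=1/(1-\varepsilon)\in(1,2)$ and $Y'=Y\oplus_2\ell_p\oplus_2\mathbb R$. Let $G$ be $r$-tangle-free.

**Step 1: extending to all vertices.** Let $m\ge1$ be such that $\ell=Lm$ satisfies $10\ell\le r$. We construct $\Psi_m:V\to Y'$ with
$$\|\Psi_m(x)-\Psi_m(y)\|\lesssim_\alpha m^{\varepsilon-1}\ \text{ if }\{x,y\}\in E,\qquad\|\Psi_m(x)-\Psi_m(y)\|\ge1\ \text{ if }d(x,y)\ge m.\tag{8}$$

Call a cycle *short* if its length is at most $2\ell+1$. If $x\notin W_\ell(G)$, the ball of radius $\ell$ around $x$ contains a short cycle, obtained by adding one edge to a breadth-first search tree. So if there are no short cycles, we can take $\Psi_m=(f_m,0,0)$.

Otherwise, let $h(x)$ be the distance from $x$ to the union of the short cycles. Then $\{h>\ell\}\subset W_\ell(G)$.

Two distinct short cycles at distance at most $8\ell+1$ would lie in one ball of radius $9\ell+1\le r$, which is impossible. So the components of the subgraph induced on $Z=\{h\le4\ell\}$ are the $4\ell$-neighborhoods of the short cycles. Each component lies in a ball of radius $5\ell$, and hence has exactly one cycle. Orient that cycle cyclically and orient all other edges of the component towards it. This gives a map $P:Z\to Z$ such that the edges inside $Z$ are exactly the pairs $\{x,Px\}$.

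With $m'=\lceil m/2\rceil$, define
$$\psi(x)=\Big(\frac1{m'}\sum_{n=0}^{m'-1}\delta_{P^nx}\Big)^{1/p}\in\ell_p(V)\qquad(x\in Z),$$
where the power is taken coordinatewise. These are unit vectors. The inequality $|a^{1/p}-b^{1/p}|^p\le|a-b|$ for $a,b\ge0$ gives
$$\|\psi(x)-\psi(Px)\|_p\le(2/m')^{1/p}\le4m^{\varepsilon-1}.$$
If $d(x,y)\ge m$, then $\psi(x)$ and $\psi(y)$ have disjoint supports.

Let $\chi_1,\chi_2:V\to[0,1]$ be $(1/\ell)$-Lipschitz functions of $h$ such that

- $\chi_1=0$ on $\{h\le\ell\}$ and $\chi_1=1$ on $\{h\ge2\ell\}$;
- $\chi_2=1$ on $\{h\le3\ell\}$ and $\chi_2=0$ on $\{h\ge4\ell\}$.

Extend $f_m$ and $\psi$ by zero, and set
$$\Psi_m=(\chi_1f_m,\ \chi_2\psi,\ h/\ell).$$
Each cutoff vanishes outside the original domain of the map it multiplies. So the edge bound in (8) follows from the bounds on the norms and increments of $f_m$ and $\psi$.

For the lower bound, any two vertices $x,y$ satisfy at least one of the following: both have $h\ge2\ell$; both have $h\le3\ell$; or $|h(x)-h(y)|\ge\ell$. If $d(x,y)\ge m$, then the first, second or third coordinate respectively separates them by at least $1$.

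**Step 2: summing over scales.** The space $X_\alpha=\ell_2\oplus_2\ell_2(Y')$ is separable, and it is uniformly convex by (F2). Define
$$f(x)=\big(\delta_x,\ (m^\alpha\Psi_m(x))_m\big),$$
where $m$ ranges over those of $1,2,4,\dots$ that satisfy $10Lm\le r$. Since $\alpha+\varepsilon<1$, (8) shows that $f$ is Lipschitz with a constant depending only on $\alpha$.

Let $x\ne y$ and $D=\min\{d(x,y),r\}$. If $D<10L$, the first coordinate gives $\|f(x)-f(y)\|\ge\sqrt2$. Otherwise, take a power of two $m$ with $D/(20L)\le m\le D/(10L)$. Then (8) gives $\|f(x)-f(y)\|\ge m^\alpha$. In both cases
$$\|f(x)-f(y)\|\ge\big(D/(20L)\big)^\alpha .$$
Rescaling $f$ completes the proof. ∎

### Proof of Corollary 3

(i) The graphs $G_n$ are $r_n$-tangle-free with $r_n\to\infty$. Each graph is finite, so $r(u)=\inf\{r_n:\operatorname{diam}G_n\ge u\}$ tends to infinity with $u$. The maps of Theorem 2 are $1$-Lipschitz and have the common lower modulus $c_\alpha\min\{u,r(u)\}^\alpha$.

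(ii) The $n$-vertex graphs of [LPS] have girth $\Omega(\log n)$ and diameter $O(\log n)$. With probability tending to $1$, a random $D$-regular graph is $\lfloor\frac15\log_{D-1}n\rfloor$-tangle-free [LuS, Lemma 2.1] and has diameter $O(\log n)$ [BF]. In both cases $\min\{d(x,y),r\}\gtrsim d(x,y)$, so Theorem 2 applies.

(iii) Apply Proposition 10 with $\varepsilon=1/2$. Let $D$ be the degree and let $\gamma_0=\sup_n\gamma(G_n,Y)$. Fix an integer $m>\max\{4,6\gamma_0C_\varepsilon^2\}$. Let $G=(V,E)$ be a member of the sequence with $|V|\ge4D^m$.

Suppose that at most $|V|/m^2$ vertices lie outside $W_{Lm}(G)$, and extend $f_m$ by zero. Its mean squared increment over edges is at most $3C_\varepsilon^2/m<1/(2\gamma_0)$. Its mean squared increment over all pairs is at least $1-2/m^2-D^m/|V|>1/2$. This contradicts the definition of $\gamma_0$.

Hence more than $|V|/m^2$ vertices lie within distance $Lm$ of a cycle of length at most $2Lm+1$. Take a maximal vertex-disjoint family of such cycles. All those vertices lie within distance $2Lm$ of the family. Since the degree is bounded, the family has $\Omega(|V|)$ members. ∎

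## 6. Proof of Theorem 1

### The lower bound (b)

Take $X=X_\alpha$ with $2\alpha=2-\delta$. Suppose first that $g\ge4$, and let $r=\lfloor g/2\rfloor-1$. Balls of radius $r$ induce trees. Since the degree is at least $3$, each of them has at least twice as many vertices as the concentric ball of radius $r-1$. So at least half of all pairs of vertices are at distance at least $r$. Theorem 2 gives
$$\gamma(G,X)\ge\tfrac12c_\alpha^2r^{2\alpha}\gtrsim_\delta g^{2-\delta}.$$
For $g=3$, the map $x\mapsto\delta_x\in\ell_2\subset X$ gives $\gamma(G,X)\ge1/2$. ∎

### The construction (a)

Let $G_n=(V_n,E_n)$ be the cubic super-expanders of [MN, Theorem 1.1]. They may have loops and multiple edges. The adjacency matrix of $G_n$ has nonnegative integer entries, with all row and column sums equal to $3$. It is therefore the sum of the matrices of three permutations $P_1,P_2,P_3$ of $V_n$. Put $P_4=\dots=P_{15}=\mathrm{id}$.

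For each prime $q>29$ with $q\equiv1\pmod4$, [LPS] provides a $30$-regular Cayley graph $H$ of a group $\Gamma$ with $|\Gamma|\le q^3$. It has generators $a_1^{\pm1},\dots,a_{15}^{\pm1}$, second adjacency eigenvalue at most $2\sqrt{29}$, and girth at least $2\log_{29}q$. Choose $q$ with $29^g\le q\le e^{O(g)}$.

Let $H_0$ be the $24$-regular Cayley graph with generators $a_4^{\pm1},\dots,a_{15}^{\pm1}$. Its second eigenvalue is at most $2\sqrt{29}+6<17$.

**The base graph.** Let $X$ be superreflexive and let $p>1$ be as in (F4). We claim that
$$\gamma(H_0,X)\lesssim_Xg^{2/p}.\tag{9}$$
We use the forward–backward martingale argument of [NPSS]. Let $(Z_t)$ be the stationary lazy random walk on $H_0$, with transition matrix $A$. By the spectral gap, there is an even $T=O(g)$ such that all entries of $A^T$ are at least $1/(2|\Gamma|)$. For $f:\Gamma\to X$,
$$f(Z_T)-f(Z_0)=\sum_{\substack{0<t<T\\ t\text{ odd}}}\big(f(Z_{t+1})-Af(Z_t)\big)-\sum_{\substack{0<t<T\\ t\text{ odd}}}\big(f(Z_{t-1})-Af(Z_t)\big).$$
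The first sum consists of martingale differences. By reversibility, so does the second when read backwards in time. Each term has $L_2(X)$-norm at most $2\|f(Z_1)-f(Z_0)\|_{L_2(X)}$. So (F4) gives
$$\frac1{2|\Gamma|^2}\sum_{h,h'\in\Gamma}\|f(h)-f(h')\|^2\le\mathbb E\|f(Z_T)-f(Z_0)\|^2\lesssim_XT^{2/p}\,\mathbb E\|f(Z_1)-f(Z_0)\|^2,$$
which proves (9).

**A covering graph.** Define $\widetilde G$ on $\Gamma\times V_n$ by joining $(h,x)$ to $(ha_i,P_ix)$ for $1\le i\le15$. This graph covers $H$, so it is $30$-regular and has girth at least $g$.

Let $f:\Gamma\times V_n\to X$ have mean squared increment $\Delta$ over the edges of $\widetilde G$, and put $\bar f(x)=\mathbb E_hf(h,x)$. The edges with $i\ge4$ form a copy of $H_0$ on each set $\Gamma\times\{x\}$. Hence
$$\mathbb E_{h,x}\|f(h,x)-\bar f(x)\|^2\le\tfrac54\gamma(H_0,X)\,\Delta .$$
Also $\bar f(x)-\bar f(P_ix)=\mathbb E_h\big(f(h,x)-f(ha_i,P_ix)\big)$. Jensen's inequality, applied for $i\le3$, gives
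$$\mathbb E_{x,y}\|\bar f(x)-\bar f(y)\|^2\le5\gamma(G_n,X)\,\Delta .$$
By the triangle inequality and (9),
$$\gamma(\widetilde G,X)\le8\gamma(H_0,X)+15\gamma(G_n,X)\lesssim_Xg^{2/p}.$$
In particular, $\widetilde G$ is connected.

**Reducing the degree.** Replace each vertex of $\widetilde G$ by a path on $28$ vertices. Attach two of its $30$ edges to each end of the path, and one to each inner vertex. Call the resulting cubic graph $G_{g,n}$.

A cycle of $G_{g,n}$ projects to a nonempty closed trail in $\widetilde G$, so the girth of $G_{g,n}$ is at least $g$. Choose one representative vertex on each path. Every vertex is within bounded distance of its representative, and the representatives of adjacent paths are within bounded distance of each other. Since the degrees are bounded, the triangle inequality gives
$$\gamma(G_{g,n},X)\lesssim1+\gamma(\widetilde G,X)$$
with an absolute constant. This proves (a) with $\delta_X=2-2/p$. ∎
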